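\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\def\Cox{\hfill $\Box$\medskip}
\def\pf{\noindent Proof: }
\def\E{{\bf E}}
\def\P{{\bf P}}
\def\Z{{\bf Z}}
\def\one{{\bf 1}}
\def\EE{{\cal E}}
\def\ee{\epsilon}
\def\conn{\leftrightarrow}
\def\br#1{\langle #1\rangle}

\begin{document}

\begin{titlepage}
\begin{center}
{\large\bf CHOOSING A FOREST FOR THE INTEGER LATTICE\\ AT ANY EDGE WEIGHT}\\
Running Head: RANDOM FORESTS
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vfill
\noindent{\bf ABSTRACT:}
Choose a forest in a large piece of $\Z^d$, $d\ge3$, with weight $\beta$ for
each edge. The infinite volume limit is called the arboreal gas. Halberstam
and Hutchcroft showed that it has at most one infinite tree when $d\le4$.
Here it is shown that when $d\ge5$ it has infinitely many, at every $\beta$
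for which it has any. At every such $\beta$, two points at distance $r$ lie
in the same finite tree with probability of order $r^{2-d}$, and when
$d\ge5$ they lie in the same tree with probability of order $r^{4-d}$. It is
also shown, for every $d\ge3$, that the density of the infinite trees is
continuous in $\beta$. In particular there is no infinite tree at the
critical point.
\vfill
\end{titlepage}

\section{Introduction}

Throughout, $\Z^d$ is the nearest neighbor lattice and $d\ge3$. Write $|x|$
for the maximum norm, $\br x$ for $\max(|x|,1)$, and $B_n(x)$ for the box
$\{y:|y-x|\le n\}$, with $B_n=B_n(0)$. A {\em forest} is a set of edges
containing no cycle. Its {\em trees} are its components, isolated vertices
included. The tree containing $x$ is $T_x$, and $x\conn y$ means $T_x=T_y$.

On a finite graph, the {\em arboreal gas} with edge weight $\beta>0$ gives
the forest $F$ a probability proportional to $\beta^{|F|}$. Thus $\beta=1$ is
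the uniform choice among all forests, and $\beta\to\infty$ gives the uniform
spanning tree. A {\em Gibbs measure} is a weak limit of arboreal gases on
finite pieces exhausting $\Z^d$, with arbitrary and possibly random
identifications among the boundary vertices. Limits along tori are
translation invariant Gibbs measures. There is only one translation invariant
Gibbs measure (Lemma~\ref{limit}). Call it $\mu=\mu_\beta$, and put
$$\theta(\beta)=\mu_\beta(|T_0|=\infty).$$

Pemantle (1991) proved that the limit of uniform spanning trees is connected
for $d\le4$, and that for $d\ge5$ it has infinitely many components, with
$x$ and $y$ in the same one with probability of order $|x-y|^{4-d}$. The
question here is whether this survives when $\beta$ is finite. The tools of
that paper are then missing, since there is no random walk construction and
no known monotonicity in $\beta$. Domination by percolation gives
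$\theta(\beta)=0$ for small $\beta$. Bauerschmidt, Crawford and Helmuth
(2024) used a renormalization group to show that $\theta(\beta)>0$ for large
$\beta$, and they found the asymptotics of the two-point function there.
Halberstam and Hutchcroft (2024) showed that infinite trees always have one
end, and that for $d\le4$ there is at most one of them. Both papers
conjecture that for $d\ge5$ there are infinitely many.

Three results are proved below. The first (Theorem~\ref{finite}) is that
whenever $\theta(\beta)>0$,
$$\mu(0\conn x,\ |T_0|<\infty)\asymp\br x^{2-d},$$
where $\asymp$ means that the ratio lies between positive constants
depending on $d$ and $\beta$. The second (Theorem~\ref{number}) is the
conjecture, in the whole percolating phase: whenever $\theta(\beta)>0$ and
$d\ge5$, there are almost surely infinitely many infinite trees, and
$$\mu(0\conn x)\asymp\br x^{4-d}.$$
The third (Theorem~\ref{continuity}) is that $\theta$ is continuous on
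$(0,\infty)$ for every $d\ge3$. So it vanishes at
$\beta_c=\inf\{\beta:\theta(\beta)>0\}$. Whether $\{\theta>0\}$ is a
half-line is not decided here, and none of the results depend on it.

The main tool is a formula of Bauerschmidt, Crawford, Helmuth and Swan
(2021), written in the coordinates of Sabot, Tarr\`es and Zeng (2017). It
expresses connection probabilities as averages of the Green's function of an
electrical network with random conductances $\beta\psi(x)\psi(y)$. The
formula and its consequences are set out in section~\ref{potentials}, which
is groundwork.

The difficulty is that, near the critical point, $\psi$ might be small enough
on thin walls to ruin the conductivity of the network. The observation that
excludes this is that $\log\psi$ is a {\em convex} function of a random
potential whose law is {\em log-concave}. The lower tail of an average of
$\psi$ is therefore controlled by two of its quantiles. If $\theta(\beta)>0$,
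the average over a large box is concentrated, and this soft fact becomes a
bound on high negative moments of $\psi$. Section~\ref{green} contains this
argument and the resulting estimates on Green's functions. The theorems on
infinite trees are in section~\ref{trees}.

\section{Random forests, random potentials and stable polynomials}
\label{potentials}

A {\em network} consists of a finite set $\Lambda$, one more vertex
$\partial$, and edges with positive weights. A forest is chosen with
probability proportional to the product of the weights of its edges. Let
$W_{xy}$ be the total weight between distinct $x,y\in\Lambda$, let
$W_{xx}=0$, and let $\eta_x$ be the total weight between $x$ and $\partial$.
For a function $k$ write $k(T)=\sum_{x\in T}k_x$. The normalizing constant is
$$Z=Z(W,\eta)=\sum_F\ \prod_{xy\in F}W_{xy}\prod_T(1+\eta(T)),$$
where $F$ ranges over forests on $\Lambda$ and $T$ over the trees of $F$.

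In a network, $x\conn y$ means that $x$ and $y$ are joined by a path avoiding
$\partial$. Call $x$ {\em rooted} if it is joined to $\partial$, and define
$$\theta(x)=\P(x\mbox{ is rooted}),\qquad
g(x,y)=\P(x\conn y,\ x\mbox{ is not rooted}).$$
Write $g[f]$ for the quadratic form $f\cdot gf$. Deleting the last edge of
the path from $x$ to $\partial$ gives the first identity below, and the
second is read off from the formula for $Z$:
\begin{equation}\label{ward}
\theta(x)=\sum_yg(x,y)\eta_y,\qquad
\frac{\partial\log Z}{\partial\eta_x}=g(x,x)=1-\theta(x).
\end{equation}

For a real function $V$ on $\Lambda$ put $H={\rm diag}(V)-W$. On the convex
set where $H$ is positive definite, put $G=H^{-1}$ and $\psi=G\eta$, and let
$\nu$ be the measure with density
\begin{equation}\label{nu}
Z^{-1}(2\pi)^{-|\Lambda|/2}(\det H)^{1/2}
\exp\left(-\tfrac12\,\one\cdot H\one-\tfrac12\,\eta\cdot G\eta
+\one\cdot\eta\right).
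\end{equation}
Expectations of functions of $V$ are taken under $\nu$. The density is
log-concave, because $\log\det H$ is concave and $\eta\cdot H^{-1}\eta$ is
jointly convex in $(\eta,H)$. On the other hand, expanding $H^{-1}$ in powers
of $W$ writes $G(x,y)$ as a sum of products of the $1/V_z$ with nonnegative
coefficients. Sums of log-convex functions are log-convex. So the entries of
$G$ and $\psi$ are nonnegative log-convex functions of $V$.

\begin{lem}\label{magic}
The measure $\nu$ is a probability measure, $\E G(x,y)=g(x,y)$, and
$\E\psi(x)=\theta(x)$. For $s\ge0$,
$$Z(W,\eta+s\one)=Z(W,\eta)\,\E\det(I+sG).$$
\end{lem}

\pf This is a form of the formula of Bauerschmidt, Crawford, Helmuth and Swan
(2021), and the combinatorial step goes back to Caracciolo et al.\ (2004). The
starting point is the following integral (Sabot, Tarr\`es and Zeng 2017 for
$\eta=0$; Letac and Weso{\l}owski 2020 for $\eta\ge0$). For every positive
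function $a$ on $\Lambda$,
$$\int_{H>0}\exp\left(-\tfrac12\,a\cdot Ha-\tfrac12\,\eta\cdot G\eta
+a\cdot\eta\right)\frac{dV}{\sqrt{\det H}}
=\frac{(2\pi)^{|\Lambda|/2}}{\prod_xa_x}.$$
Let $\nu_0$ be the probability measure obtained from $a=\one$, so that
$d\nu=Z^{-1}\det H\,d\nu_0$. The integral shows that the logarithm of
$\int\exp(-\frac12\sum_x(a_x^2-1)V_x)\,d\nu_0$ is a constant minus
$$\sum_{\{x,y\}}W_{xy}a_xa_y+\sum_x(\eta_xa_x+\log a_x).$$
Differentiate in the variables $a_x^2$. Under $\nu_0$, the mean of $V_x$ is
$m_x=1+\eta_x+\sum_yW_{xy}$, the covariance of $V_x$ and $V_y$ is $-W_{xy}$
for $x\ne y$, and joint cumulants of three or more distinct coordinates
vanish. So if the polynomial $Q$ has degree at most one in each variable,
\begin{equation}\label{wick}
\int Q\,d\nu_0=(MQ)(m),\qquad
M=\prod_{\{x,y\}}\Big(1-W_{xy}\frac{\partial^2}{\partial V_x\partial V_y}\Big).
\end{equation}

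Apply this to $Q=\det H$. Write $H=L+{\rm diag}(k)$, where $L$ is the
Laplacian of $W$. The point $V=m$ corresponds to $k=1+\eta$. By the
matrix-forest theorem, $\det H=\sum_F\prod_{xy\in F}W_{xy}\prod_Tk(T)$.
Differentiating in $V_x$ and $V_y$ kills the terms with $x\conn y$, and
otherwise removes the factors of $T_x$ and $T_y$. The coefficient $-W_{xy}$
may then be viewed as joining these two trees by a marked edge. Thus $M\det H$
is a sum over forests with at most one marked edge in each tree. A tree $T$
contributes $k(T)-(|T|-1)=1+\eta(T)$, so $\int\det H\,d\nu_0=Z$.

The cofactor $G(x,y)\det H$ is the same sum over forests with $x\conn y$, with
the factor of $T_x$ omitted. The same computation gives $\E G=g$, and then
$\E\psi=\theta$ by (\ref{ward}). Finally, $Q=\det(H+sI)$ amounts to replacing
$\eta$ by $\eta+s\one$ in $m$. \Cox

\begin{lem}\label{basic}
In any network the following hold.

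(i) For each real $f$, the form $g[f]$ does not increase when some $\eta_u$
is increased, or when $u$ is identified with $\partial$. (In the second case
$g$ is extended by zero.)

(ii) Let $f\ge0$, $X=f\cdot\psi$ and $Y=f\cdot Gf$. Then for $s\ge0$,
$$\E\exp\left(-s(X-\E X)-s^2Y/2\right)\le1.$$

(iii) If $\eta$ is replaced by $\eta+s\one$, the derivative of
$\sum_x\theta(x)$ at $s=0$ is at most $\sum_{x,y}\E G(x,y)^2$.
\end{lem}

\pf A real polynomial is {\em stable} if it does not vanish when all its
variables have positive imaginary part. The polynomial
$\det({\rm diag}(V)-W+tff^{T})$ is stable in $(V,t)$. Each factor of $M$
preserves stability (Lieb and Sokal 1981; Borcea and Br\"and\'en 2010), and so
does fixing variables at real values, provided the result is not zero. Apply
$M$, and set $V=m$ except that $V_u=m_u+s$. By (\ref{wick}) the result is
$$Z\,(1+t\,g[f])=b_0+b_1s+(b_2+b_3s)t,$$
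where $Z$ and $g$ belong to the network with $\eta_u+s$ in place of $\eta_u$.
Stability of this polynomial implies $b_1b_2\ge b_0b_3$ (Br\"and\'en 2007).
Hence $g[f]=(b_2+b_3s)/(b_0+b_1s)$ is nonincreasing in $s$. Letting
$s\to\infty$ identifies $u$ with $\partial$, and (i) follows. When $f$ is a
point mass, (i) says that two edges at $\partial$ are negatively correlated.
For uniform forests that is proved in the preprint arXiv:2612.09960's
contemporary, arXiv:2612.21051.

Pr\'ekopa's theorem (1973) says that marginals of log-concave functions are
log-concave. Applied to (\ref{nu}), it shows that $\log Z$ is concave in
$\eta$. By (\ref{nu}) and (\ref{ward}),
$$\E\,e^{-sX-s^2Y/2+s f\cdot\one}=\frac{Z(W,\eta+sf)}{Z(W,\eta)}
\le e^{sf\cdot(\one-\theta)},$$
which is (ii).

For (iii), assume the bound is finite. By (\ref{ward}) the derivative is
minus the second derivative of $\log Z(W,\eta+s\one)$. By Lemma~\ref{magic}
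this equals $\E\,{\rm tr}(G^2)-{\rm Var}({\rm tr}\,G)$. \Cox

Now let $\Lambda\subset\Z^d$ be finite and let $h\ge0$. Give every lattice
edge weight $\beta$, identify all vertices outside $\Lambda$ with $\partial$,
and join each vertex of $\Lambda$ to $\partial$ by one more edge of weight
$h$ (no edge if $h=0$). Quantities for this network carry the subscript
$\Lambda,h$, or just $\Lambda$ when $h=0$. By Lemma~\ref{basic}(i), the form
$g_{\Lambda,h}$ increases with $\Lambda$ and decreases with $h$. Its entries
therefore converge, as $\Lambda$ increases to $\Z^d$, to a translation
invariant kernel $g_{\beta,h}$, and
\begin{equation}\label{mono}
g_{\Lambda,h}[f]\le g_{\beta,h}[f],\qquad
\theta(\beta,h):=1-g_{\beta,h}(0,0)=\inf_{\Lambda\ni x}\theta_{\Lambda,h}(x).
\end{equation}

\begin{lem}\label{limit}
Let $\mu$ be a translation invariant Gibbs measure. Then $\mu$ is ergodic, and
it is the weak limit of the averages of $\P_{B_n(x)}$ over $x\in B_n$. In
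particular it is unique. Moreover
$$\mu(0\conn x,\ |T_0|<\infty)=g_{\beta,0}(0,x),$$
so $\theta(\beta)=\theta(\beta,0)$.
\end{lem}

\pf Let $E_n$ be the set of edges touching $B_n$. Two facts are taken from
Halberstam and Hutchcroft (2024, section 2 and Theorem 1.4). First, given the
forest outside $E_n$ and a random boundary condition, the forest in $E_n$ is
an arboreal gas. The boundary condition identifies vertices in the same
outside tree, and may also identify different infinite outside trees. Second,
every infinite tree has one end.

It follows that all the infinite outside trees touching $E_n$ are identified.
Otherwise two of them would be joined with positive conditional probability,
creating a doubly infinite path. Call their common class $\partial$. The
conditional law is then that of a network in which $0$ is rooted exactly when
$T_0$ is infinite. Identify the remaining outside vertices with $\partial$ and
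use Lemma~\ref{basic}(i). Letting $n\to\infty$,
\begin{equation}\label{half}
\mu(|T_0|<\infty)\ge g_{\beta,0}(0,0).
\end{equation}

Next is a concentration inequality. Consider the arboreal gas on any graphwith $m$ edges. Pad $F$ to size $m$ with a uniform subset of $m$ dummy
elements. The padded set has a homogeneous strongly log-concave law (Anari et
al.\ 2024, Theorem 4.1; Br\"and\'en and Huh 2020, Theorem 4.10 and Proposition
3.1). Suppose $f(F)$ changes by at most $b$ when one edge is changed.
Corollary 2 of Cryan, Guo and Mousa (2021) then gives
$$\P(|f-\E f|\ge t)\le2\exp(-t^2/8b^2m).$$

Let $f$ be the sum of those translates of a fixed cylinder indicator that
depend only on edges inside $B_n$. Under any boundary condition, the event
that no edge leaving $B_n$ is present has probability at least
$\exp(-Cn^{d-1})$. Given this event, the forest is the arboreal gas on $B_n$
with no identifications. By concentration, conditioning on the event moves the
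mean of $f$ by $O(n^{d-1/2})$. So the means of $f/|B_n|$ under all boundary
conditions agree up to $O(n^{-1/2})$, and $f/|B_n|$ is concentrated around
this common value. This proves the convergence and the ergodicity.

Finally, the event that $T_0$ is a given finite set is a cylinder event, and
for large $\Lambda$ it forces $0$ to be unrooted. Summing over such sets,
\begin{align*}
\mu(x\in T_0,\ |T_0|<\infty)&\le g_{\beta,0}(0,x),\\
\mu(x\notin T_0,\ |T_0|<\infty)&\le g_{\beta,0}(0,0)-g_{\beta,0}(0,x).
\end{align*}
By (\ref{half}) both are equalities. \Cox

\section{Green's functions}\label{green}

Fix $p=80d$. Let $\ee=\ee(d)$ be a small constant, to be chosen in the next
proof. Say that $(\beta,h)$, with $0\le h\le1$, is {\em good} with parameters
$w\ge1$ and $\theta_*>0$ if
$$\theta(\beta,h)\ge\theta_*\qquad\mbox{and}\qquad
g_{\beta,h}[\one_{B_w}]\le\ee\,\theta_*^2\,|B_w|^2.$$
Increasing $h$ within $[0,1]$ preserves goodness. By Lemma~\ref{limit} and
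dominated convergence,
\begin{equation}\label{soft}
\frac{g_{\beta,0}[\one_{B_w}]}{|B_w|^2}
\le\int_{|T_0|<\infty}\frac{|T_0\cap B_{2w}|}{|B_w|}\,d\mu\longrightarrow0
\qquad(w\to\infty).
\end{equation}
So $(\beta,0)$ is good for some parameters whenever $\theta(\beta)>0$.

Below, $C$ and $\kappa$ are positive constants that may change from line to
line. They may depend on $d$, $w$, $\theta_*$ and a compact subinterval of
$(0,\infty)$ containing $\beta$, but never on $\Lambda$ or $h$. Set $\psi=1$
outside $\Lambda$. The equation $H\psi=\eta$ then reads
\begin{equation}\label{schr}
V_x\psi(x)=h+\beta\sum_{y\sim x}\psi(y),\qquad x\in\Lambda,
\end{equation}
and $\psi$ is everywhere positive. The next lemma is the key step.

\begin{lem}\label{moments}
If $(\beta,h)$ is good, then $\E\psi(x)^p+\E\psi(x)^{-p}\le C$ for every
finite $\Lambda$ and every $x$.
\end{lem}

\pf Assume $x\in\Lambda$ and let $B=B_w(x)$. Suppose first that
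$B\subset\Lambda$. Take $f=\one_B/|B|$ in Lemma~\ref{basic}(ii), so that $X$
is the average of $\psi$ over $B$. By (\ref{mono}), the mean
$\bar\theta=\E X$ is at least $\theta_*$, and $\E Y\le\ee\bar\theta^2$. Put
$y=\sqrt\ee\,\bar\theta^2$ and $s=\bar\theta/2y$. On the event
$\{X\le\bar\theta/2,\ Y\le y\}$ the exponent in Lemma~\ref{basic}(ii) is at
least $\bar\theta^2/8y$. Hence
$$\nu(X\le\bar\theta/2)\le q:=\sqrt\ee+e^{-1/(8\sqrt\ee)},\qquad
\nu(X\le2\bar\theta)\ge1/2,$$
the second by Markov's inequality.

Since $\log X$ is convex in $V$, the set $\{(V,t):\log X\le t\}$ is convex.
Since $\nu$ is log-concave, Pr\'ekopa's theorem shows that $\nu(X\le e^t)$ is
a log-concave function of $t$. The two estimates therefore extrapolate to
$$\nu\left(X\le4^{-j}\bar\theta/2\right)\le q(2q)^j,\qquad j=0,1,2,\ldots.$$
Choose $\ee$ so that $2q\cdot4^{2p}\le1/2$. Then $\E X^{-2p}\le C$.

To pass from $X$ to $\psi(x)$ a bound on $V$ is needed. Fix $z\in\Lambda$. Let
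$a_z=2^{-1/2}$, and let $a_y=1$ for $y\ne z$. In (\ref{nu}) make the
substitution $H'_{xy}=a_xH_{xy}a_y$. It yields
$$\E\,e^{V_z/4}=a_z^{-3}\,e^{(1-a_z)(2d\beta+h)}\,
\frac{Z(W',\eta')}{Z(W,\eta)},$$
where $W'_{xy}=a_xa_yW_{xy}$ and $\eta'_x=a_x\eta_x$. The last ratio is at
most one, so $\E e^{V_z/4}\le C$. Consequently
$\Pi=\prod_{z\in B\cap\Lambda}(1+V_z/\beta)$ satisfies $\E\Pi^{2p}\le C$.

By (\ref{schr}), $\psi(y)\le(V_z/\beta)\psi(z)$ whenever $z\in\Lambda$ and
$y\sim z$. Iterate this along self-avoiding paths from $x$ in $B$. If
$B\subset\Lambda$ this gives $X\le\Pi\psi(x)$. If not, follow a path to its
first vertex outside $\Lambda$ to get $1\le\Pi\psi(x)$. In either case
$\E\psi(x)^{-p}\le C$, by the Cauchy--Schwarz inequality.

For positive moments, condition on all the $V_y$ with $y\ne x$. Taking a Schur
complement, $\zeta=1/G(x,x)$ is $V_x$ minus a constant, and $\det H$ is a
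constant multiple of $\zeta$. Also, for a constant $b>0$, one has
$\psi(x)=b/\zeta$, and $\eta\cdot G\eta$ is a constant plus $b^2/\zeta$. So
the conditional law of $\psi(x)$ is proportional to
$$t^{-3/2}e^{-b(t+1/t)/2}\,\frac{dt}t,\qquad t>0.$$
The substitution $t\mapsto1/t$ gives $\E\psi(x)^p=\E\psi(x)^{3-p}\le C$. \Cox

The next two lemmas concern arbitrary positive conductances $c_e$ on the edges
of $\Z^d$. Write $\EE(u,v)=\sum_ec_e\nabla u(e)\nabla v(e)$ and
$\EE(u)=\EE(u,u)$. Call $u$ {\em subharmonic} at $x$ if
$\sum_{y\sim x}c_{xy}(u(y)-u(x))\ge0$. Estimates of the following kind, with
moments in place of uniform ellipticity, are due to Andres, Deuschel and
Slowik (2016). A short proof by the method of Stampacchia (1965) is included
because the dependence on the conductances matters.

\begin{lem}\label{meanvalue}
Let $R\ge1$ be an integer. Let $u\ge0$ be subharmonic at every point of
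$B=B_R(x_*)$, and put
$$A=1+R^{-d}\sum_{e\text{ touching }B}(c_e^{2d}+c_e^{-2d}).$$
Then $u(x_*)\le CAR^{-d}\sum_{x\in B}u(x)$, where $C$ depends only on $d$.
\end{lem}

\pf Let $\rho(x)=R+1-|x-x_*|$, and let $x_0$ maximize $\rho^{2d}u$ over $B$.
We may assume $u(x_0)=1$. Put $r=\rho(x_0)/4$. It is enough to show that
\begin{equation}\label{mass}
\sum_{x\in B}u(x)\ge\kappa\,r^{2d}/(AR^d),
\end{equation}
because $R^{2d}u(x_*)\le(4r)^{2d}$. If $r<1$ this is trivial, so let $r\ge1$.

The box $B_{2r}(x_0)$ lies in $B$, and $u\le4^d$ on it. Put
$\phi(x)=4^d|x-x_0|/r$. For $k\ge0$ let $v_k=(u-\phi-k)_+$ on this box and
$v_k=0$ elsewhere. The support $S_k$ of $v_k$ lies within distance $r$ of
$x_0$, so the set $E_k$ of edges touching $S_k$ lies in the box.
Subharmonicity gives $\EE(u,v_k)\le0$. Hence
$\EE(v_k)\le\EE(u-\phi,v_k)\le-\EE(\phi,v_k)$, and so
$\EE(v_k)\le Cr^{-2}\sum_{E_k}c_e$. By the Cauchy--Schwarz and H\"older
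inequalities,
$$\sum_e|\nabla v_k|\le\frac Cr\Big(\sum_{E_k}c_e^{-1}\Big)^{1/2}
\Big(\sum_{E_k}c_e\Big)^{1/2}
\le\frac Cr\,(AR^d)^{1/2d}\,|S_k|^{1-1/2d}.$$
The Sobolev inequality $\|v\|_{d/(d-1)}\le C\sum_e|\nabla v|$ on $\Z^d$ now
gives, for $k'>k$,
$$(k'-k)\,|S_{k'}|^{1-1/d}\le C_1r^{-1}(AR^d)^{1/2d}\,|S_k|^{1-1/2d}.$$

Let $s=|S_{1/2}|$, $k_0=1/2$ and
$k_{j+1}=k_j+2C_1r^{-1}(AR^d\,2^{-j}s)^{1/2d}$. By induction
$|S_{k_j}|\le2^{-j}s$, so $S_{k_j}$ is eventually empty. Since
$u(x_0)-\phi(x_0)=1$, it follows that $1\le1/2+Cr^{-1}(AR^ds)^{1/2d}$. As
$u>1/2$ on $S_{1/2}$, this is (\ref{mass}). \Cox

For finite $\Lambda$, let $\Gamma_\Lambda$ be the Green's function of the
conductances $c$, killed outside $\Lambda$. It vanishes off
$\Lambda\times\Lambda$, and $\EE(\Gamma_\Lambda(y,\cdot),\phi)=\phi(y)$ for
every $\phi$ supported in $\Lambda$.

\begin{lem}\label{gamma}
Let the conductances be random, with $\E c_e^{40d}+\E c_e^{-40d}\le K$ for
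every $e$. With constants depending only on $d$ and $K$:

(i) $(\E\,\Gamma_\Lambda(x,y)^6)^{1/6}\le C\br{x-y}^{2-d}$ for all
$\Lambda$, $x$ and $y$.

(ii) If $r\ge C$ is an integer and $\Lambda\supset B_{2r}(y)$, then with
probability at least $0.9$, $\Gamma_\Lambda(y,z)\ge\kappa r^{2-d}$ for all
$z\in B_r(y)$.
\end{lem}

\pf Suppose $|x-y|\ge3$. Let $R=\lfloor|x-y|/3\rfloor$ and
$D=B_R(x)\cup B_R(y)$. The function $\Gamma_\Lambda$ is subharmonic in each
variable off the diagonal. Applying Lemma~\ref{meanvalue} in each variable,
$$\Gamma_\Lambda(x,y)\le CA_xA_yR^{-2d}\;\one_D\cdot\Gamma_\Lambda\one_D,$$
where $A_x$ and $A_y$ are the values of $A$ for the two boxes. Let $j$ be the
current in $\Z^d$, with unit conductances, that flows to infinity from a unit
source at each point of $D$. Then $\sum_ej(e)^2\le CR^{d+2}$. By Thomson's
principle,
$$\one_D\cdot\Gamma_\Lambda\one_D\le\sum_ej(e)^2/c_e.$$
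By Minkowski's inequality the $L^{18}$ norms of $A_x$, $A_y$ and this sum are
at most $C$, $C$ and $CR^{d+2}$. H\"older's inequality gives (i). If
$|x-y|<3$, use Thomson's principle alone, with $D=\{x,y\}$.

For (ii) let $u=\Gamma_\Lambda(y,\cdot)$, and let $b$ be its maximum on the
sphere $S=\{z:|z-y|=r\}$. By the maximum principle $u\le b$ outside the
sphere. Let $\phi$ be $1$ on $B_r(y)$ and $0$ off $B_{2r}(y)$, with
$|\nabla\phi|\le1/r$. Since $\EE(u\wedge b)\le\EE(u,u\wedge b)\le b$,
$$1=\EE(u,\phi)=\EE(u\wedge b,\phi)\le(b\,\EE(\phi))^{1/2}.$$
As $\E\,\EE(\phi)\le Cr^{d-2}$, it follows that $b\ge\kappa r^{2-d}$ with
probability at least $0.95$.

Now use the Harnack inequality of Andres, Deuschel and Slowik (2016, Theorem
1.3). Suppose a function is positive and harmonic on a large ball in the graph
metric, and that the averages over that ball of $(\sum_{z'\sim z}c_{zz'})^{2d}$
and $(\sum_{z'\sim z}1/c_{zz'})^{2d}$ are at most $K'$. Then on the concentric
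ball of half the radius, its maximum is at most $C(d,K')$ times its minimum. A
bounded number of overlapping balls of radius about $r/4$, centered on $S$,
cover $S$. Choose $K'$ so that all their doubles satisfy the hypothesis with
probability at least $0.95$. On this event $\min_Su\ge\kappa b$. The minimum
of $u$ over $B_r(y)$ is attained on $S$, which proves (ii). \Cox

Return to the network $(\Lambda,h)$, and give every edge of $\Z^d$ the
conductance
$$c_{xy}=\beta\psi(x)\psi(y).$$
By (\ref{schr}), for $u$ supported in $\Lambda$,
$$(\psi u)\cdot H(\psi u)=\EE(u)+h\sum_x\psi(x)u(x)^2.$$
The last term is an extra killing, which can only decrease a Green's function.
Hence
\begin{equation}\label{ground}
G(x,y)\le\psi(x)\psi(y)\Gamma_\Lambda(x,y),\quad\mbox{with equality if }h=0.
\end{equation}

\begin{thm}\label{finite}
If $(\beta,h)$ is good, then for every finite $\Lambda$,
\begin{equation}\label{ir}
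g_{\Lambda,h}(x,y)\le(\E\,G(x,y)^4)^{1/4}\le C\br{x-y}^{2-d}.
\end{equation}
For every $d\ge3$ and every $\beta$ with $\theta(\beta)>0$,
$$\mu(0\conn x,\ |T_0|<\infty)\asymp\br x^{2-d}.$$
\end{thm}

\pf By Lemma~\ref{moments} the conductances satisfy the hypothesis of
Lemma~\ref{gamma}. Then (\ref{ir}) follows from (\ref{ground}) and H\"older's
inequality. If $\theta(\beta)>0$ then $(\beta,0)$ is good. For large
$\Lambda$, with probability at least $1/2$, both $\psi(0)$ and $\psi(x)$
exceed $\kappa$ and $\Gamma_\Lambda(0,x)\ge\kappa\br x^{2-d}$. So
$g_\Lambda(0,x)\ge\kappa\br x^{2-d}$. Let $\Lambda$ increase and use
Lemma~\ref{limit}. \Cox

\section{Number and density of the infinite trees}\label{trees}

The estimate (\ref{ir}) holds for {\em every} finite set $\Lambda$. It
therefore survives conditioning on a path of the forest, and this takes the
place of the random walk construction of the uniform spanning tree.

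Take $h=0$. If $x$ is rooted, let $\gamma_x$ be the set of vertices of
$\Lambda$ on its path to $\partial$, and otherwise let $\gamma_x$ be empty.
The last edge of the path is a lattice edge. Say that $x$ {\em exits} at its
endpoint outside $\Lambda$.

\begin{lem}\label{paths}
Let $\theta(\beta)>0$. Under $\P_\Lambda$, condition either on the path from a
rooted vertex to $\partial$, or on the path joining two vertices of an
unrooted tree. Let $\gamma$ be its set of vertices in $\Lambda$. Then the rest
of the forest has law $\P_{\Lambda\setminus\gamma}$. The conditional
probability that $y$ is {\em attached} at a given $z\in\gamma$, meaning that
$y=z$ or that $y$ exits $\Lambda\setminus\gamma$ at $z$, is at most
$C\br{y-z}^{2-d}$. Consequently
\begin{align}
\P_\Lambda(z\in\gamma_x)&\le C\br{x-z}^{2-d},\label{one}\\
\P_\Lambda(v\in\gamma_x,\ z\in\gamma_v)&\le C\br{x-v}^{2-d}\br{v-z}^{2-d}.
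\label{two}
\end{align}
\end{lem}

\pf In both cases a set of further edges is allowed exactly when it has no
cycle after $\gamma$ is identified with $\partial$. This gives the conditional
law. Deleting the last edge shows that $y$ exits $\Lambda\setminus\gamma$
through the edge $z'z$ with probability $\beta g_{\Lambda\setminus\gamma}(y,z')$,
and (\ref{ir}) applies. For (\ref{one}), condition on the path from $z$ and
note that $x$ must be attached at $z$. For (\ref{two}), condition on the path
from $v$, and then use (\ref{one}). \Cox

\begin{thm}\label{number}
Suppose $\theta(\beta)>0$. If $d=3$ or $4$, then $\mu$-almost surely there is
exactly one infinite tree. If $d\ge5$, then $\mu$-almost surely there are
infinitely many infinite trees, and
$$\mu(x\conn y)\asymp\br{x-y}^{4-d}.$$
\end{thm}

\pf By ergodicity the infinite trees cover a set of density $\theta(\beta)$.
The case $d\le4$ is then Theorem 1.1 of Halberstam and Hutchcroft (2024).
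Assume $d\ge5$.

If $x$ is rooted and $x\conn y$, then $y$ is attached to $\gamma_x$ at some
vertex $z$. By Lemma~\ref{paths},
\begin{equation}\label{upper}
\P_\Lambda(x\conn y)\le g_\Lambda(x,y)+C\sum_z\br{x-z}^{2-d}\br{y-z}^{2-d}
\le C\br{x-y}^{4-d}.
\end{equation}
Connection by a path of bounded length is a cylinder event, so this bound
passes to $\mu$ by Lemma~\ref{limit}.

The number of trees now comes from the counting argument of Pemantle (1991).
The expected number of connected pairs in $B_n$ is $O(n^{d+4})=o(n^{2d})$. On
the event that there are at most $k$ infinite trees, the number of such pairs
is at least $(\theta(\beta)-o(1))^2|B_n|^2/k$. By Fatou's lemma this event has
probability zero for every $k$.

It remains to prove the lower bound. Let $r=|x-y|$. By Theorem~\ref{finite} we
may assume that $r$ is large. Take $\Lambda$ to contain a box around $x$ that
is sufficiently large in terms of $r$. Put
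$$K=\gamma_x\cap B_r(x),\qquad J=\sum_{v,z\in K}\br{v-z}^{2-d}.$$
The plan is to show that $K$ has capacity of order $r^2$, and that $y$ is
attached to $\gamma_x$ with probability at least of order $r^{2-d}$ times this
capacity. By (\ref{two}), and since $2d-4>d$,
\begin{equation}\label{energy}
\E J\le C\sum_{v\in B_r(x)}\br{x-v}^{2-d}\sum_z\br{v-z}^{4-2d}\le Cr^2.
\end{equation}

The next claim is that $\E|K|\ge\kappa r^2$. Let $\ell$ be a large integer,
assume $r\ge16\ell$, and let $r/4\le|x-z|\le r/2$. Put
$z'=z+(\ell,0,\ldots,0)$. Let $U$ be the event that $x\conn z$ and $x$ is
unrooted. On $U$, condition on the path $\gamma$ from $x$ to $z$. By
(\ref{mono}) and Lemma~\ref{paths}, the vertex $z'$ is rooted with conditional
probability at least
$$\theta(\beta)-C\sum_{v\in\gamma}\br{z'-v}^{2-d}.$$
Conditioning instead on the path from $v$ to $z$ shows that
$\P_\Lambda(U,\ v\in\gamma)\le C\br{x-v}^{2-d}\br{v-z}^{2-d}$. Also, by
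separating the terms with $|x-v|<|x-z|/2$ from the rest,
$$\sum_v\br{x-v}^{2-d}\br{v-z}^{2-d}\br{z'-v}^{2-d}\le Cr^{2-d}\ell^{4-d}.$$
Theorem~\ref{finite} gives $\P_\Lambda(U)\ge\kappa r^{2-d}$. So $\ell$ can be
fixed, independently of $r$, in such a way that
$$\P_\Lambda(U,\ z'\mbox{ is rooted})\ge\kappa r^{2-d}.$$

On this event, go along the segment from $z$ to $z'$, and add each edge that
does not create a cycle in the network. Afterwards $x$ is rooted, and its path
to $\partial$ uses a new edge. This map is at most $2^\ell$ to one and changes
weights by a bounded factor. So $\gamma_x$ meets the segment with probability
at least $\kappa r^{2-d}$. Summing over $z$ proves the claim.

Now condition on the path from $x$ to $\partial$, and suppose
$y\notin\gamma_x$. Let $\psi$ and $c$ be the field and conductances for
$\Lambda\setminus\gamma_x$. By (\ref{ground}), the probability that $y$ exits
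through an edge $z'z$ is
$$\beta g_{\Lambda\setminus\gamma_x}(y,z')
=\E\left[\psi(y)\,\Gamma_{\Lambda\setminus\gamma_x}(y,z')\,c_{z'z}\right].$$
So $y$ is attached to $\gamma_x$ with probability $\E[\psi(y)u(y)]$. Here
$u(y)$ is the chance that the random walk from $y$ with conductances $c$ hits
$\gamma_x$ before leaving $\Lambda$. Let $\Gamma_\Lambda$ be the Green's
function of these same conductances, killed only outside $\Lambda$. The
equilibrium measure of $K$ has mass at least
$|K|^2/(\one_K\cdot\Gamma_\Lambda\one_K)$, and therefore
$$u(y)\ge\min_{z\in K}\Gamma_\Lambda(y,z)\cdot
\frac{|K|^2}{\one_K\cdot\Gamma_\Lambda\one_K}.$$
By Lemmas~\ref{moments} and~\ref{gamma}, with probability at least $1/2$ one
has $\psi(y)\ge\kappa$, the minimum is at least $\kappa r^{2-d}$, and the
denominator is at most $CJ$. Thus the conditional probability of $x\conn y$ is
at least $\kappa r^{2-d}|K|^2/J$. This is also true if $y\in\gamma_x$, since
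$J\ge(2r)^{2-d}|K|^2$. By the Cauchy--Schwarz inequality and (\ref{energy}),
\begin{equation}\label{lower}
\P_\Lambda(x\conn y,\ x\mbox{ is rooted})\ge
\kappa r^{2-d}\,\frac{(\E|K|)^2}{\E J}\ge\kappa r^{4-d}.
\end{equation}

To pass to $\mu$, the connecting path must be shown not to escape to infinity.
Let $z$ be the vertex at which $y$ is attached to $\gamma_x$. The probability
that $z\notin B_N$ is bounded by a tail of the sum in (\ref{upper}). By
(\ref{two}), the probability that $z\in B_N$ while the path from $x$ to $y$
leaves $B_R$ is at most
$$C\sum_{z\in B_N}\sum_{v\notin B_R}
\left(\br{x-v}^{2-d}+\br{y-v}^{2-d}\right)\br{v-z}^{2-d}.$$
Both bounds are uniform in $\Lambda$, and they tend to zero as $R\to\infty$
and then $N\to\infty$. So for large $R$, half of the bound in (\ref{lower})
holds for the cylinder event that $x$ and $y$ are joined inside $B_R$.
Lemma~\ref{limit} completes the proof. \Cox

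The last theorem uses the field $h$. Goodness limits how fast
$\theta(\beta,h)$ can fall as $h$ decreases, and as long as it has not fallen
far, goodness persists.

\begin{thm}\label{continuity}
For every $d\ge3$, the function $\theta(\beta)$ is continuous on $(0,\infty)$.
In particular $\theta(\beta_c)=0$.
\end{thm}

\pf By (\ref{mono}), $\theta(\beta,h)$ is an infimum of continuous functions.
It is therefore upper semicontinuous. It is also nondecreasing in $h$, so
$\theta(\beta,h)\downarrow\theta(\beta)$ as $h\downarrow0$. It remains to
prove lower semicontinuity at a point $\beta_0$ with
$\theta_0=\theta(\beta_0)>0$.

Two preliminary facts come from the partition function. By (\ref{ward}) and
(\ref{mono}),
$$\lim_{n\to\infty}|B_n|^{-1}\frac{\partial}{\partial h}\log Z_{B_n,h}
=1-\theta(\beta,h).$$
The logarithm of $Z$ is convex in $\log h$, so $h(1-\theta(\beta,h))$ is
nondecreasing. As $\theta(\beta,h)$ is nondecreasing too, it is continuous in
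$h>0$. Next, a forest has at most $|\Lambda|$ edges, so
$0\le\partial\log Z/\partial\beta\le|\Lambda|/\beta$. Hence
$\int_0^{h_1}\theta(\beta,h)\,dh$ is continuous in $\beta$. By monotonicity in
$h$ it follows that
\begin{equation}\label{start}
\liminf_{\beta\to\beta_0}\theta(\beta,h_1)\ge\theta_0
\qquad\mbox{for every }h_1>0.
\end{equation}

Put $\theta_*=\theta_0/2$, and fix any $\delta>0$ smaller than both
$\theta_*$ and $\ee\theta_*^2/3$. By (\ref{soft}) choose $B=B_w$ with
$g_{\beta_0,0}[\one_B]<\delta|B|^2$. Then choose a finite $\Lambda_0\supset B$
for which, at $\beta=\beta_0$ and $h=0$,
$$g_{\Lambda_0,h}[\one_B]<\delta|B|^2,\qquad
\max_{x\in B}\theta_{\Lambda_0,h}(x)<\theta_0+\delta.$$
These are finitely many strict inequalities between continuous functions. So
they hold whenever $|\beta-\beta_0|\le a$ and $0\le h\le a$, for some positive
$a<\min(1,\beta_0/2)$.

Suppose $(\beta,h)$ is in this range and
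\begin{equation}\label{boot}
\theta(\beta,h)\ge\theta_0-\delta.
\end{equation}
The matrix $g_{\beta,h}-g_{\Lambda_0,h}$ is positive semidefinite, and its
diagonal entries on $B$ are at most $2\delta$. So all its entries on
$B\times B$ are at most $2\delta$, and $g_{\beta,h}[\one_B]\le3\delta|B|^2$.
Thus $(\beta,h')$ is good with parameters $w$ and $\theta_*$ for all
$h'\in[h,1]$.

For any $s>0$ one has $G(x,y)^2\le sG(x,y)+s^{-2}G(x,y)^4$. By (\ref{ward}),
$\sum_yg_{\Lambda,h'}(x,y)\le1/h'$. By (\ref{ir}), $\sum_y\E G(x,y)^4\le C$,
since $4(d-2)>d$. Taking $s=(h')^{1/3}$ gives
$$\sum_y\E\,G(x,y)^2\le C(h')^{-2/3}$$
in the network $(\Lambda,h')$. Insert this in Lemma~\ref{basic}(iii) with
$\Lambda=B_n$, integrate over $h'$, divide by $|B_n|$ and let $n\to\infty$.
The conclusion is that (\ref{boot}) implies
\begin{equation}\label{gain}
\theta(\beta,h)\ge\theta(\beta,h_1)-C_2h_1^{1/3}\qquad(h\le h_1\le a),
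\end{equation}
with $C_2$ independent of $\beta$, $h$ and $h_1$.

Choose $h_1\in(0,a]$ with $C_2h_1^{1/3}\le\delta/3$. By (\ref{start}),
$\theta(\beta,h_1)\ge\theta_0-\delta/3$ for all $\beta$ close enough to
$\beta_0$. For such $\beta$, (\ref{gain}) shows that $\theta(\beta,h)$ takes
no value in $[\theta_0-\delta,\ \theta_0-2\delta/3)$ for $0<h\le h_1$. It is
continuous in $h$ and lies above this interval at $h_1$, so it stays above.
Letting $h\downarrow0$ gives $\theta(\beta)\ge\theta_0-\delta$. Since $\delta$
was arbitrary, $\theta$ is continuous at $\beta_0$.

Finally, $0<\beta_c<\infty$ by the results recalled in the introduction, and
$\theta$ vanishes on $(0,\beta_c)$. By continuity $\theta(\beta_c)=0$. \Cox

\section*{References}
\begin{list}{}{\leftmargin2em\itemindent-2em\itemsep0pt}
\item Anari, N., Liu, K., Oveis Gharan, S. and Vinzant, C. (2024). Log-concave
polynomials III: Mason's ultra-log-concavity conjecture for independent sets
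of matroids. {\em Proc. Amer. Math. Soc.} {\bf 152}.
\item Andres, S., Deuschel, J.-D. and Slowik, M. (2016). Harnack inequalities
on weighted graphs and some applications to the random conductance model.
{\em Probab. Theory Related Fields} {\bf 164}.
\item Bauerschmidt, R., Crawford, N. and Helmuth, T. (2024). Percolation
transition for random forests in $d\ge3$. {\em Invent. Math.} {\bf 237}.
\item Bauerschmidt, R., Crawford, N., Helmuth, T. and Swan, A. (2021). Random
spanning forests and hyperbolic symmetry. {\em Comm. Math. Phys.} {\bf 381}.
\item Borcea, J. and Br\"and\'en, P. (2010). Multivariate P\'olya--Schur
classification problems in the Weyl algebra. {\em Proc. London Math. Soc.}
{\bf 101}.
\item Br\"and\'en, P. (2007). Polynomials with the half-plane property and
matroid theory. {\em Adv. Math.} {\bf 216}.
\item Br\"and\'en, P. and Huh, J. (2020). Lorentzian polynomials.
{\em Ann. of Math.} {\bf 192}.
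\item Caracciolo, S., Jacobsen, J., Saleur, H., Sokal, A. and Sportiello, A.
(2004). Fermionic field theory for trees and forests. {\em Phys. Rev. Lett.}
{\bf 93}.
\item Cryan, M., Guo, H. and Mousa, G. (2021). Modified log-Sobolev
inequalities for strongly log-concave distributions. {\em Ann. Probab.}
{\bf 49}. arXiv:1903.06081.
\item Halberstam, N. and Hutchcroft, T. (2024). Uniqueness of the infinite
tree in low-dimensional random forests. {\em Probab. Math. Phys.} {\bf 5}.
arXiv:2302.12224.
\item Letac, G. and Weso{\l}owski, J. (2020). Multivariate reciprocal inverse
Gaussian distributions from the Sabot--Tarr\`es--Zeng integral.
{\em J. Multivariate Anal.} {\bf 175}.
\item Lieb, E. and Sokal, A. (1981). A general Lee--Yang theorem for
one-component and multicomponent ferromagnets. {\em Comm. Math. Phys.}
{\bf 80}.
\item {\em Negative correlation for spanning forests} (2026). Preprint,
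arXiv:2612.21051. (This is the source meant in the proof of
Lemma~\ref{basic}; no result from it is used.)
\item Pemantle, R. (1991). Choosing a spanning tree for the integer lattice
uniformly. {\em Ann. Probab.} {\bf 19}.
\item Pr\'ekopa, A. (1973). On logarithmic concave measures and functions.
{\em Acta Sci. Math. (Szeged)} {\bf 34}.
\item Sabot, C., Tarr\`es, P. and Zeng, X. (2017). The vertex reinforced jump
process and a random Schr\"odinger operator on finite graphs.
{\em Ann. Probab.} {\bf 45}.
\item Stampacchia, G. (1965). Le probl\`eme de Dirichlet pour les \'equations
elliptiques du second ordre \`a coefficients discontinus.
{\em Ann. Inst. Fourier} {\bf 15}.
\end{list}

\end{document}
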